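\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bz}{{\bf z}}
\newcommand{\sB}{{\sf B}}
\newcommand{\im}{{\rm i}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
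\newcommand{\ra}{\rangle}

\title{Almost global existence for some quasilinear Hamiltonian PDEs
on arbitrary compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an abstract theorem of almost global existence for Hamiltonian PDEs
whose nonlinearity may have the same order as the linear part. It applies on any
compact Riemannian manifold, in any dimension, with or without boundary. Besides
a weak nonresonance condition, we assume that the linearized operator is
symplectically conjugate to a multiple of the free one, up to lower order terms.
For almost every value of a parameter, we deduce almost global existence for the
Landau--Lifshitz equation and other Schr\"odinger maps, for Schr\"odinger
equations with derivatives in the nonlinearity, for wave maps with a potential and
for the Kirchhoff equation with a mass. Without the conjugacy assumption we show
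that stability can be lost only after one higher norm has grown beyond any
prescribed power of the inverse size of the datum.
\end{abstract}

\tableofcontents

\section{Introduction}

On a compact manifold the linear waves of a Hamiltonian PDE do not decay. For a
quadratic nonlinearity and a smooth datum of size $\ep$, the local theory therefore
gives a lifespan of order $\ep^{-1}$ only. One speaks of almost global existence
when the solution stays small and regular up to times $\ep^{-r}$, for every $r$.

In dimension one and on Zoll manifolds this is known for semilinear equations
\cite{Bam03,BG06,BDGS} and for several quasilinear ones
\cite{Del12,Del15,BD,FI,BMM}. These results rest on lower bounds for the small
divisors in terms of the third largest frequency involved. On a general manifold
one can only expect
\begin{equation}\label{weak}
|\omega_1\pm\omega_2\pm\dots\pm\omega_n|\geq
\gamma\,(\max_i\omega_i)^{-\tau}
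\end{equation}
for the nontrivial combinations. Under \eqref{weak}, Bernier, Faou and Gr\'ebert
\cite{BFG} treated the Klein--Gordon equation on $\mathbb T^d$, with a loss of
derivatives. Bambusi, Feola and Montalto \cite{BFM} obtained stability without loss
for Schr\"odinger and beam equations on all flat tori, and \cite{BFLM} extended this
to manifolds with globally integrable geodesic flow. Bambusi, Bernier, Gr\'ebert and
Imekraz \cite{BBGI} then proved almost global existence, again with a loss, on every
closed manifold.

In these last four papers the nonlinearity is a \emph{bounded} vector field on the
phase space. The introduction of \cite{BFM} singles out two problems that were
open in higher dimension: general manifolds, and unbounded perturbations. For the
second one, apart from spheres \cite{Del15}, the published results known to us
concern flat tori and give a fixed power of $\ep^{-1}$
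\cite{IP,BH,FM,FGI,FMM}. The difficulty lies in the part of the Hamiltonian that is
quadratic in the high modes. When it is unbounded, it is usually handled by
paradifferential conjugations, and these depend on a detailed knowledge of the
geodesic flow.

\medskip
Here we treat unbounded perturbations, up to the maximal order, with no assumption
on the geometry. The abstract result is Theorem \ref{main}. Its structural assumption
(Hypothesis \ref{hyp.iso}) says that the solution may change the principal symbol of
the linearized equation only by a symplectic change of frame and by a factor
independent of the space variable. It is automatic for perturbations of lower order
than the linear part, and it also holds for the geometric equations and for the
Kirchhoff equation.

A typical consequence concerns the Landau--Lifshitz equation
\begin{equation}\label{LL}
\pa_t{\bf n}={\bf n}\times(\Delta{\bf n}-m_0n_1{\bf e}_1-m\,n_2{\bf e}_2),
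\qquad {\bf n}(t):\cM\to\mathbb S^2 .
\end{equation}
\emph{On any compact manifold $\cM$, for every $m_0>0$ and almost every $m>0$,
sufficiently smooth solutions starting $\ep$-close to ${\bf e}_3$ exist and remain
$O(\ep)$-close to ${\bf e}_3$ for times $\ep^{-r}$, with $r$ arbitrary.} If there is
a boundary, we impose Neumann or Dirichlet conditions and the usual compatibility
conditions on the datum. In Section \ref{appli} we prove the same for
(1) Schr\"odinger maps with an anisotropy, (2) derivative Schr\"odinger equations
with a random spectral multiplier on closed manifolds, (3) wave maps with a
potential, and (4) the Kirchhoff equation with a mass. To our knowledge these are the
first almost global results for unbounded perturbations on a general manifold. For the
Kirchhoff equation without mass, see \cite{BH} on tori and \cite{LX} for typical data
in dimension one.

\medskip
Our normal form acts on trajectories, not on the phase space. We extract from a
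solution its \emph{on-shell} part, in which each mode oscillates at a time frequency
close to its linear frequency, and we express the rest as a function of it. For low
modes ``close'' means closer than the small divisors. For very high modes we allow a
window proportional to the frequency. Outside such a window the inverse of the linear
operator recovers its full order, and this is why quasilinear terms do no harm. By
\eqref{weak}, the equation for the on-shell part is almost invariant under some phase
rotations. Each rotation produces a loop of approximate solutions, whose Poincar\'e
integral is almost conserved. It follows that the high on-shell modes remain smaller
than any given power of $\ep$ in a weak norm. Hypothesis \ref{hyp.iso} is used only
afterwards, to get a polynomial bound on a strong norm, and interpolation closes the
argument.

Several ingredients come from earlier work. The combination of a very small weak norm
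with a polynomial growth estimate is the strategy of \cite{BFG,BBGI}; for such
estimates in linear problems see \cite{MR}. The analysis in time frequency is related
to modulated Fourier expansions \cite{CHL}, and the use of loops to Kruskal's theory
of adiabatic invariants \cite{Kru}. Measuring regularity by time derivatives is
classical for mixed problems \cite{Kato,DH}. Hypothesis \ref{hyp.iso} is an abstract
version of the moving frames used for Schr\"odinger maps \cite{CSU}. The
nonresonance Lemma \ref{lem.nr} is a variant of a result of Delort and Szeftel
\cite{DS}.

\medskip
There are two limitations. First, as in \cite{BFG,BBGI} and unlike in \cite{BFM}, the
datum must be small in a stronger norm than the one we control. Second, we do not prove
almost global existence for all quasilinear equations. If the characteristic speeds
really depend on the point through the solution, the linearized flow may grow
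exponentially (compare \cite{CR}). In that case we obtain only the alternative of
Theorem \ref{alternative}.

\section{The abstract theorem}

\subsection{Phase space}

Let $E$ be a real Hilbert space, with scalar product $\la\cdot,\cdot\ra$ and norm
$\|\cdot\|$; in the applications it is the energy space. Let $S$ be a compact, injective,
skew-adjoint operator on $E$. The symplectic form is $\la S\cdot,\cdot\ra$. We write
\[
\cA:=S^{-1}=\cJ\Lambda,\qquad \Lambda:=|\cA|,\qquad \cJ^2=-1 .
\]
The eigenvalues $\omega>0$ of $\Lambda$ are the \emph{frequencies}. For $a=\pm\omega$,
let $\Pi_a$ be the projector of the complexification of $E$ onto the eigenspace where
$\cA=\im a$. For $s\in\R$, let $E^s$ be the space with norm $\|z\|_s:=\|\Lambda^sz\|$.
Note that
\begin{equation}\label{sympl}
|\la Sz,w\ra|\leq\|z\|_{-1/2}\|w\|_{-1/2}.
\end{equation}

We also fix Banach spaces $E=X_0\supset X_1\supset\dots\supset X_\nu=:X$, with continuous
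embeddings. We put $X_i:=X$ for $i>\nu$, and we assume that
\begin{equation}\label{elliptic}
S\in\cL(X_i,X_{i+1})\qquad\text{for all }i\geq0 .
\end{equation}
Hence $E^i\subset X_i$. The inclusion may be strict, as happens when there is a boundary.

\subsection{The class of perturbations}

We call a map \emph{regular} if it is $C^\infty$ and each of its derivatives is bounded.
Let $\cU$ be a ball of $X$ centered at $0$. We study the equation
\begin{equation}\label{eq}
S\dot z=z+g(z).
\end{equation}

\begin{hypothesis}\label{hyp.g}
The map $g:\cU\to X$ is regular, with $g(0)=0$ and $dg(0)=0$. The operator $B(z):=dg(z)$
extends to a symmetric operator on $E$. The map $B:\cU\to\cL(Y)$ is regular for each of the
spaces $Y=X_0,\dots,X_\nu,E^{1/2}$.
\end{hypothesis}

By symmetry, $g$ is the gradient in $E$ of $G(z):=\int_0^1\la g(tz),z\ra dt$. So \eqref{eq}
is the Hamiltonian system of $H=\frac12\|z\|^2+G$. By duality, $B$ is also regular with values
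in $\cL(E^{-1/2})$. We do not ask $g$ to be smoothing, so the vector field $\cA g$ can have the
same order as $\cA$.

In the proof we will also use the equations
\begin{equation}\label{eqphi}
S\dot z=z+\phi(t)g(z),
\end{equation}
with $\phi\in C^\infty(\R;[0,1])$. The derivatives of all our cutoffs $\phi$ obey the same
bounds, and all constants are uniform in $\phi$.

Let $K_0:=2\nu+2$. For $K\geq K_0$, consider the space of jets $\bz=(z_0,\dots,z_K)$,
\[
\bX_K:=\prod_{j=0}^KX_{K-j},\qquad |\bz|_K:=\sum_{j=0}^K\|z_j\|_{X_{K-j}} .
\]
Let $g_j(t,z_0,\dots,z_j)$ be the expression given by the chain rule for
$\pa_t^j[\phi\, g(z)]$ when $\pa_t^iz=z_i$. It is a sum of terms
$\phi^{(l)}d^ng(z_0)(z_{j_1},\dots,z_{j_n})$, with $j_1\geq\dots\geq j_n\geq1$ and
$l+\sum j_i=j$. If $j\leq K+2$, then $j_2\leq K-\nu$, so all the arguments but the first
belong to $X$. We read such a term as $[d^{n-1}B(z_0)(z_{j_2},\dots,z_{j_n})]z_{j_1}$. It follows
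that $(g_0,\dots,g_K)$ is a regular map from a ball of $\bX_K$ to $\bX_K$, vanishing to second
order at $0$.

\begin{definition}{\bf (Compatible data).}
A point $z\in\cU$ is \emph{compatible of order $K$} if there is $\bz\in\bX_K$ with $z_0=z$ and
\[
Sz_{j+1}=z_j+g_j(t,z_0,\dots,z_j),\qquad 0\leq j<K .
\]
This jet is unique, and we put $|z|_K:=|\bz|_K$. A \emph{solution of order $K$} is a solution
whose jet $(z,\dot z,\dots,\pa_t^Kz)$ is continuous with values in $\bX_K$.
\end{definition}

\subsection{Statement of the main result}

The first assumption is the precise form of \eqref{weak}.

\begin{hypothesis}\label{hyp.nr}
The set of the frequencies is partitioned into clusters $\Omega_\alpha$ with the following
properties.
\begin{itemize}
\item[(NR.1)] There is $c_0\geq1$ such that $\sup\Omega_\alpha\leq c_0\inf\Omega_\alpha$ for all
$\alpha$.
\item[(NR.2)] For every $p$ there are $\gamma_p>0$ and $\tau_p\geq1$ such that the following holds
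for all $N\geq1$. Let $n\leq p$, let $\omega_1,\dots,\omega_n\leq N$ be frequencies, possibly repeated,
and let $\sigma_i=\pm1$. If $\sum_{i:\,\omega_i\in\Omega_\alpha}\sigma_i\neq0$ for some $\alpha$, then
\[
\Big|\sum_{i=1}^n\sigma_i\omega_i\Big|\geq\gamma_pN^{-\tau_p}.
\]
\end{itemize}
\end{hypothesis}

The \emph{superactions} are $I_\alpha(z):=\|\Pi_{\Omega_\alpha}z\|_{-1/2}^2$, where
$\Pi_{\Omega_\alpha}$ is the spectral projector of $\Lambda$ on $\Omega_\alpha$. The second
assumption concerns the Hessian $1+B(z)$ of $H$.

\begin{hypothesis}\label{hyp.iso}
There are $\beta\in(0,1]$ and regular maps $\ell:\cU\to\R$ and $U:\cU\to\cL(E)$, with $\ell(0)=1$,
$U(0)=1$ and $U(z)^TSU(z)=S$, such that
\[
D(z):=1+B(z)-\ell(z)\,U(z)^TU(z)
\]
is of lower order. By this we mean that, for $z\in\cU$, $\zeta\in X$ and $w\in E$,
\begin{equation}\label{lower}
|\la[dD(z)\zeta]w,w\ra|\leq C\|\zeta\|_X\|w\|^{2-\beta}\|Sw\|^\beta .
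\end{equation}
\end{hypothesis}

For a perturbation of lower order than the linear part one takes $\ell=1$ and $U=1$.

\begin{theorem}\label{main}
Assume Hypotheses \ref{hyp.g}, \ref{hyp.nr} and \ref{hyp.iso}. For all integers $r\geq1$ and
$k\geq4K_0+4$ there exist $K>k$, $\ep_0>0$ and $C>0$ with the following property. If $z^{\rm in}$ is
compatible of order $K$ for \eqref{eq} and
\begin{equation}\label{datum}
|z^{\rm in}|_K\leq\ep<\ep_0,
\end{equation}
then \eqref{eq} has a unique solution of order $k+1$ on $[-\ep^{-r},\ep^{-r}]$ with
$z(0)=z^{\rm in}$. On this interval
\begin{equation}\label{concl}
|z(t)|_k\leq C\ep,\qquad \sum_\alpha|I_\alpha(z(t))-I_\alpha(z(0))|\leq\ep^{5/2}.
\end{equation}
\end{theorem}

We deduce it from the next result, which needs no structural assumption.

\begin{theorem}\label{alternative}
Assume Hypotheses \ref{hyp.g} and \ref{hyp.nr}. For $r$ and $k$ as above there exist $K>k$,
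$\ep_0>0$ and $C>0$ such that, under \eqref{datum}, the following holds. There is
$T_*\in(0,\ep^{-r}]$ such that the solution exists, is of order $k+1$ and satisfies \eqref{concl} on
$[-T_*,T_*]$, and
\[
\text{either}\quad T_*=\ep^{-r}\qquad\text{or}\qquad\sup_{|t|\leq T_*}|z(t)|_{k+1}>\ep^{-r}.
\]
\end{theorem}

We will need the following local theory, which is proved in Appendix \ref{app}. We write
$a\lesssim b$ for $a\leq Cb$, and $a\simeq b$ if also $b\lesssim a$. The constants may depend on
the equation and on the fixed integers, but never on $\ep$, on time or on $\phi$.

\begin{proposition}\label{local}
Assume Hypothesis \ref{hyp.g} and let $K\geq K_0$. There is $\rho_K>0$ such that the following
holds for \eqref{eqphi}.
\begin{itemize}
\item[(i)] If $|z|_K\leq\rho_K$, then $|z|_K\simeq\|z_K\|$. If moreover $z$ is compatible of order
$K+1$, then $|z|_K\simeq\|Sz_{K+1}\|$ and $|z|_{K+1}\simeq\|z_{K+1}\|$.
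\item[(ii)] A datum at time $t_0$ which is compatible of order $K+1$, with $|z(t_0)|_K<\rho_K$,
gives rise to a solution of order $K+1$, unique in $C^1(X)$. It can be continued as long as
$|z(t)|_K<\rho_K$, and
\begin{equation}\label{gronwall}
|z(t)|_{K+1}\lesssim|z(t_0)|_{K+1}\exp\Big(C\Big|\int_{t_0}^t|z|_K\,dt'\Big|\Big).
\end{equation}
\end{itemize}
\end{proposition}

\section{Normal form}\label{NF}

In this section we assume Hypotheses \ref{hyp.g} and \ref{hyp.nr}. Given $r$ and $k$, we put
\[
M:=(2k+3)(r+2),\qquad p:=4M,\qquad s_0:=K_0+\tfrac12,
\]
\[
L:=\ep^{-1/2},\quad N:=\ep^{-\eta},\quad N_1:=12pc_0N,\quad
\delta:=\frac{\gamma_{p+1}}{4p\,(2N_1)^{\tau_{p+1}}},\quad
\kappa:=|\log\ep|\frac{N_1}{\delta}.
\]
We fix $\eta>0$ so small that, for small $\ep$,
\begin{equation}\label{eta}
\kappa N^{2k+1}\leq\ep^{-1/4},\qquad\text{and hence}\qquad L\delta\geq\ep^{-1/4}.
\end{equation}
A cluster, and each of its frequencies, is \emph{low} if the cluster meets $[0,N]$, and \emph{high}
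otherwise. Low frequencies are at most $c_0N$, and high frequencies exceed $N$. We denote by
$\Pi^\leq$ and $\Pi^\perp$ the corresponding projectors.

In order to work with solutions defined on all of $\R$, we switch off the nonlinearity slowly. Fix a
smooth $\varphi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $T\geq0$
we use in \eqref{eqphi} the cutoff
\begin{equation}\label{phiT}
\phi(t)=\phi_T(t):=\varphi\big((|t|-T)/L\big).
\end{equation}

For functions of $t\in\R$ we write $\|f\|_{\infty,s}:=\sup_t\|f(t)\|_s$ and
$\|f\|_\infty:=\|f\|_{\infty,0}$. The \emph{spectrum} of a bounded function is the support of its
Fourier transform in $t$; thus $e^{\im at}$ has spectrum $\{a\}$. Let $\cX$ be the Banach space of
the functions whose jet $(f,\dots,\pa_t^{K_0}f)$ is bounded and uniformly $\frac12$-H\"older
continuous with values in $\bX_{K_0}$. Composition with a regular map is regular on H\"older spaces.
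Hence $z\mapsto\phi g(z)$ is a regular map from a ball of $\cX$ to $\cX$, vanishing to second order
at $0$.

Let $\lambda$ run over the numbers $2^n\min\omega$, $n\geq0$, and let $\pi_\lambda$ be the projector
on the frequencies in $[\lambda,2\lambda)$. To each block we attach the width
\[
\delta_\lambda:=\delta\quad\text{if }\lambda\leq N_1,\qquad
\delta_\lambda:=\lambda/2\quad\text{if }\lambda>N_1 .
\]

\begin{definition}{\bf (On-shell functions).}
A bounded function $y:\R\to E$ is \emph{on shell} if the spectrum of $\Pi_ay$ lies in
$[a-\delta_\lambda,a+\delta_\lambda]$ whenever $|a|\in[\lambda,2\lambda)$. For such a function we put
\[
[y]_s:=\sup_\lambda\lambda^s\|\pi_\lambda y\|_\infty .
\]
\end{definition}

Let $\chi$ be a real Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals
$1$ near $0$. Put $\chi_1(t):={\bf 1}_{t>0}-\int_{-\infty}^t\chi$, which is bounded and rapidly
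decreasing. We define two operators block by block:
\begin{equation}\label{PR}
\begin{aligned}
(P\pi_\lambda f)(t)&:=\int\delta_\lambda\chi(\delta_\lambda t')\,e^{t'\cA}\pi_\lambda f(t-t')\,dt',\\
(R\pi_\lambda f)(t)&:=\int\chi_1(\delta_\lambda t')\,\cA e^{t'\cA}\pi_\lambda f(t-t')\,dt'.
\end{aligned}
\end{equation}
They commute with time translations and with the $\Pi_a$, and $Pf$ is on shell. We can now state the
main result of the section.

\begin{theorem}\label{NF.theorem}
Let $z$ be a solution of \eqref{eqphi}, \eqref{phiT} on $\R$, with $\sup_t|z(t)|_k\lesssim\ep$. Put
$y:=Pz$ and $y^\perp:=\Pi^\perp y$. Let $\Pi$ be either $\Pi^\perp$ or the projector on a union of low
clusters, and put $Q_\theta:=e^{\theta\cJ\Pi}$. Then there is a smooth $2\pi$-periodic loop
$\theta\mapsto z^\theta\in\cX$, with $z^0=z$ and $\|z^\theta\|_\cX+\|\pa_\theta z^\theta\|_\cX\lesssim\ep$,
such that
\begin{align}
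z^\theta&=Q_\theta y+R\,\phi g(z^\theta),\label{loop1}\\
S\dot z^\theta&=z^\theta+\phi g(z^\theta)+e^\theta.\label{loop2}
\end{align}
The remainder satisfies, uniformly in $\theta$, $\Pi$ and $T$,
\begin{equation}\label{rem}
\|e^\theta\|_{\infty,1/2}\lesssim\ep^{2M}+[y^\perp]_{s_0}^{\,\iota},
\end{equation}
with $\iota=2$ if $\Pi=\Pi^\perp$, and $\iota=1$ otherwise.
\end{theorem}

\subsection{Homological equation}

Since $\chi_1'$ is the Dirac mass minus $\chi$, an integration by parts in \eqref{PR} gives
\begin{equation}\label{homo}
(S\pa_t-1)R=R(S\pa_t-1)=1-P .
\end{equation}
So $R$ solves the linear equation away from the shell. The next lemma says that it does so with no loss
of regularity.

\begin{lemma}\label{lem.PR}
\begin{itemize}
\item[(i)] If $y$ is on shell, then $\|y\|_\cX\lesssim[y]_{s_0}$ and
$\|\pa_t^ky\|_\infty\lesssim[y]_{k+1/2}$. Moreover $[Pf]_{s_0}\lesssim\|f\|_\cX$, and
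$[Pf]_l\lesssim\|\pa_t^lf\|_\infty$ for integer $l\geq0$.
\item[(ii)] $\|Rf\|_\cX\lesssim\kappa\|f\|_\cX$.
\item[(iii)] For all $s$ and $n$ one has
$\|Rf\|_{\infty,s}\lesssim\kappa\|f\|_{\infty,s}+\ep^n\|\dot f\|_{\infty,s}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\kappa_0:=N_1/\delta$. The group $e^{t\cA}$ is unitary. Hence, in the norm $\|\cdot\|_{\infty,s}$,
the operator $P\pi_\lambda$ has norm $O(1)$, and $R\pi_\lambda$ has norm
$O(\lambda/\delta_\lambda)=O(\kappa_0)$. We use Bernstein's inequalities and the Littlewood--Paley
description of H\"older spaces, which hold for Banach valued functions of $t$.

(i) If $y$ is on shell, the spectrum of $\pi_\lambda y$ lies in $\lambda/2\leq|\xi|\leq5\lambda/2$. So
$\pa_t^j\pi_\lambda y$, as a function with values in $E^{K_0-j}\subset X_{K_0-j}$, has size
$O(\lambda^{-1/2}[y]_{s_0})$ and Lipschitz constant $O(\lambda^{1/2}[y]_{s_0})$. Summing over $\lambda$
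gives the first bound, and the second one is similar. The function $P\pi_\lambda f$ depends only on the
part of $f$ with time frequency $|\xi|\simeq\lambda$. This part is $O(\lambda^{-s_0}\|f\|_\cX)$ and
$O(\lambda^{-l}\|\pa_t^lf\|_\infty)$, which gives the other two bounds.

(ii), (iii) Suppose first that $f$ is a Littlewood--Paley piece: its spectrum lies in
$\lambda'/2\leq|\xi|\leq2\lambda'$, or in $|\xi|\leq2\lambda'$ if $\lambda'=\min\omega$. We claim that
\begin{equation}\label{piece}
\|Rf\|_{\infty,s}\lesssim\kappa_0\|f\|_{\infty,s}.
\end{equation}
Let $w_\lambda:=R\pi_\lambda f$. If $\lambda\geq8\lambda'$, then $P\pi_\lambda f=0$, and \eqref{homo} gives
\[
\|w_\lambda+\pi_\lambda f\|_{\infty,s}=\|S\dot w_\lambda\|_{\infty,s}
\lesssim\kappa_0(\lambda'/\lambda)\|f\|_{\infty,s}.
\]
If $\lambda<8\lambda'$, we write \eqref{homo} as $\dot w_\lambda=\cA(w_\lambda+\pi_\lambda f-P\pi_\lambda f)$
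and get $\|w_\lambda\|_{\infty,s}\lesssim\kappa_0(\lambda/\lambda')\|f\|_{\infty,s}$. For the lowest piece
this last bound is immediate. Since $\sum_{\lambda\geq8\lambda'}\pi_\lambda$ is an orthogonal projector,
\eqref{piece} follows by summation.

For general $f$ we apply \eqref{piece} to each piece. There are $O(|\log\ep|)$ pieces with
$\lambda'\leq\ep^{-n-1}$, and each of the others is $O(\|\dot f\|_{\infty,s}/\lambda')$. This proves (iii).
It also follows from \eqref{piece} that $R$ has norm $O(\kappa_0)$ on $C^{1/2}_b(\R;E)$. So, for $f\in\cX$
and $w=Rf$, we control $\pa_t^{K_0}w$ in $C_b^{1/2}(\R;X_0)$. By \eqref{homo}, $w=S\dot w-f+Pf$. Using
\eqref{elliptic} and (i), we then control $\pa_t^jw$ in $C_b^{1/2}(\R;X_{K_0-j})$ by downward induction
on $j$.
\end{proof}

\subsection{The reduced equation}

By Lemma \ref{lem.PR}(ii), there is $c>0$ such that, for $\|y\|_\cX\leq c/\kappa$, the equation
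\begin{equation}\label{fixed}
z=y+R\,\phi g(z)
\end{equation}
has a unique solution $z=\Phi(y)$ with $\|z\|_\cX\leq2c/\kappa$. Define
\[
\cN(y):=P\,\phi g(\Phi(y)).
\]
The map $z\mapsto\kappa^2\phi g(z/\kappa)$ is regular on a fixed ball, uniformly in $\kappa$, and $R/\kappa$
is uniformly bounded. By the implicit function theorem, $y\mapsto\kappa\Phi(y/\kappa)$ and
$y\mapsto\kappa^2\cN(y/\kappa)$ are uniformly regular. Therefore
\begin{equation}\label{dN}
[d^n\cN(y)(y_1,\dots,y_n)]_{s_0}\lesssim\kappa^{n-2}\prod_i\|y_i\|_\cX .
\end{equation}

The Taylor coefficient $\cN_n:=d^n\cN(0)/n!$ vanishes for $n\leq1$. For $n\geq2$ it is obtained by iterating
\eqref{fixed}. It is thus a finite sum of compositions of the maps $d^jg(0)$ with $j\geq2$, of $R$, of at
most $n-1$ multiplications by $\phi$, and of a final $P$.

Let $\tilde\phi$ be the convolution of $\phi$ with $\delta\chi(\delta\,\cdot)$. Its spectrum lies in
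$[-\delta,\delta]$. Since $\phi^{(j)}=O(L^{-j})$, we have
$\|\phi-\tilde\phi\|_{C^{K_0+1}}\lesssim(L\delta)^{-j}$ for every $j$. Let $\tilde\cN_n$ be the symmetric
multilinear map obtained from $\cN_n$ by replacing $\phi$ with $\tilde\phi$. By \eqref{eta}, the two maps
differ by $O(\ep^j)$ for every $j$. Taylor's formula and \eqref{dN} give, for $\|y\|_\cX\lesssim\ep$,
\begin{equation}\label{taylor}
\Big[\cN(y)-\sum_{n=2}^p\tilde\cN_n(y,\dots,y)\Big]_{s_0}\lesssim\ep^{2M}.
\end{equation}

The nonresonance condition is used only in the following lemma. We call $a=\pm\omega$ low or high according
to $\omega$.

\begin{lemma}\label{lem.sel}
Let $y$ be on shell, $n\leq p$, and let at most one among $a_1,\dots,a_n$ be high. Assume that
$\Pi_b\,\tilde\cN_n(\Pi_{a_1}y,\dots,\Pi_{a_n}y)\neq0$. Then one of the following holds.
\begin{itemize}
\item[1.] One of the $a_i$ is high, and $b$ is high and has the same sign.
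\item[2.] The number $b$ and all the $a_i$ are low, and for every $\alpha$
\[
{\rm sign}(b){\bf 1}_{|b|\in\Omega_\alpha}=\sum_i{\rm sign}(a_i){\bf 1}_{|a_i|\in\Omega_\alpha}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $a_0:=-b$. Compact spectra add under bounded multilinear maps, $R$ does not enlarge them, and the output
is on shell. So there are $\xi_0,\dots,\xi_n$ with $|\sum\xi_i|\leq(n-1)\delta$, such that each
$|\xi_i-a_i|$ is at most the width of the block of $a_i$. In particular $\xi_i$ has the sign of $a_i$.

Suppose that case 1 does not hold. Then the high numbers among $a_0,\dots,a_n$, if any, all have the same
sign. The low ones have $|\xi_i|\leq c_0N+\delta$. Hence the high ones have
\[
|\xi_i|\leq(p+1)(c_0N+\delta)+p\delta\leq N_1/2 .
\]
In a block with $\lambda>N_1$ one would have $|\xi_i|>N_1/2$. So all the blocks involved have width $\delta$,
and $|a_i|<2N_1$ for all $i$. It follows that
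\[
\Big|\sum_{i=0}^na_i\Big|\leq2p\delta<\gamma_{p+1}(2N_1)^{-\tau_{p+1}}.
\]
By (NR.2), the signs of $a_0,\dots,a_n$ add up to zero in each cluster. This excludes high numbers, since they
have the same sign, and we are in case 2.
\end{proof}

\subsection{Proof of the normal form theorem}

By Lemma \ref{lem.PR}(i) we have $[y]_k\lesssim\ep$. The operators $Q_\theta$, $\Pi$ and $\cJ$ preserve on-shell
functions and do not increase $[\,\cdot\,]_s$. So $\theta\mapsto Q_\theta y$ is a smooth loop of size $O(\ep)$ in
$\cX$. Define $z^\theta:=\Phi(Q_\theta y)$; then \eqref{loop1} and the bounds on $z^\theta$ hold. Applying $R$ and
$P$ to \eqref{eqphi}, we find that $z$ solves \eqref{fixed}, so that $z^0=z$, and that
\[
(S\pa_t-1)y=\cN(y).
\]
If we apply $S\pa_t-1$ to \eqref{loop1} and use \eqref{homo}, we get \eqref{loop2} with
\[
e^\theta=Q_\theta\cN(y)-\cN(Q_\theta y).
\]
This function is on shell, so it is enough to bound $[e^\theta]_{s_0}$.

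By \eqref{taylor} we can replace $\cN$ with $\sum_{n\leq p}\tilde\cN_n$. We insert $y=\Pi^\leq y+y^\perp$ and expand.
Since $\kappa\ep\leq1$, by \eqref{dN} the terms with at least $\iota$ factors $y^\perp$ are
$O([y^\perp]_{s_0}^\iota)$. We claim that the other terms cancel exactly in $e^\theta$.

As $[y]_k<\infty$ and $k>s_0$, the series $\sum_\lambda\pi_\lambda y$ converges in $\cX$. So it suffices to consider
a single term $\Pi_b\tilde\cN_n(\Pi_{a_1}y,\dots,\Pi_{a_n}y)$. On the range of $\Pi_a$, the operator $Q_\theta$ is the
multiplication by $e^{\im q(a)\theta}$, where $q(a)={\rm sign}(a)$ if $|a|$ is one of the frequencies selected by $\Pi$,
and $q(a)=0$ otherwise. The term cancels if $q(b)=\sum q(a_i)$. If $\Pi=\Pi^\perp$, at most one $a_i$ is high, and this
identity holds in both cases of Lemma \ref{lem.sel}. Otherwise no $a_i$ is high, so we are in case 2, and the identity
holds again. This proves \eqref{rem}.\qed

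\section{Dynamics and proof of the main result}

We first extract an almost invariant quantity from each loop.

\begin{lemma}\label{lem.inv}
In the situation of Theorem \ref{NF.theorem}, let $T\leq\ep^{-r}+1$ and put
$\mu_\Pi:=\|\Pi y\|_{\infty,-1/2}+\ep^{2M}$. Then, for all $t\in\R$,
\begin{equation}\label{inv}
\Big|\|\Pi y(t)\|_{-1/2}^2-\|\Pi y(0)\|_{-1/2}^2\Big|\lesssim
\kappa\ep\,\mu_\Pi^2+\ep^{-r}\big(\ep^{2M}+[y^\perp]_{s_0}^{\,\iota}\big)\mu_\Pi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta^\theta:=\pa_\theta z^\theta$, and consider the Poincar\'e integral
\[
\cI(t):=\frac1{2\pi}\int_0^{2\pi}\la z^\theta(t),S\zeta^\theta(t)\ra\,d\theta .
\]
Differentiating \eqref{loop1} gives $\zeta^\theta=\cJ Q_\theta\Pi y+R\,\phi B(z^\theta)\zeta^\theta$. The operator
$B(z^\theta)$ has norm $O(\ep)$ on $E^{-1/2}$, and the time derivative of $\phi B(z^\theta)\zeta^\theta$ is bounded. So
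Lemma \ref{lem.PR}(iii) yields
\[
\|\zeta^\theta-\cJ Q_\theta\Pi y\|_{\infty,-1/2}\lesssim\kappa\ep\|\zeta^\theta\|_{\infty,-1/2}+\ep^{2M+1}.
\]
As $\kappa\ep$ is small, we obtain $\|\zeta^\theta\|_{\infty,-1/2}\lesssim\mu_\Pi$, and the left hand side is
$O(\kappa\ep\mu_\Pi)$. Integrating in $\theta$,
\[
z^\theta=(z-\Pi y)+Q_\theta\Pi y+O(\kappa\ep\mu_\Pi)\qquad\text{in }E^{-1/2}.
\]
The first term does not depend on $\theta$, so it does not contribute to $\cI$. By \eqref{sympl} and
$S\cJ=\Lambda^{-1}$,
\[
\cI(t)=\|\Pi y(t)\|_{-1/2}^2+O(\kappa\ep\mu_\Pi^2).
\]
On the other hand, an integration by parts in $\theta$ and \eqref{loop2} give
\[
\dot\cI=-\frac1\pi\int_0^{2\pi}\la S\dot z^\theta,\zeta^\theta\ra d\theta
=-\frac1\pi\int_0^{2\pi}\la e^\theta,\zeta^\theta\ra d\theta,
\]
because $\la z^\theta+\phi g(z^\theta),\zeta^\theta\ra=\pa_\theta\big(\frac12\|z^\theta\|^2+\phi G(z^\theta)\big)$. By
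\eqref{rem}, this proves \eqref{inv} for $|t|\leq T+3L$.

For $|t|\geq T+3L$, the time $t$ is at distance at least $L$ from the support of $\phi$. By the decay of $\chi_1$ and
\eqref{eta}, $z(t)-y(t)=R\phi g(z)(t)=O(\ep^{2M})$. On each of these two half-lines $z$ solves the linear equation, so
$\|\Pi z\|_{-1/2}$ is constant there. Hence \eqref{inv} holds for all $t$.
\end{proof}

Now fix an integer $K\geq\max\{k+1,2M/\eta\}$ and a datum satisfying \eqref{datum}. Let $z^{[T]}$ be the corresponding
solution of \eqref{eqphi}, \eqref{phiT}. It coincides with the solution of \eqref{eq} for $|t|\leq T+L$. When it is
global, we put
\[
\mu(T):=\|\Pi^\perp Pz^{[T]}\|_{\infty,-1/2}.
\]
Since $\ep L\to0$, \eqref{gronwall} and a continuity argument give
\begin{equation}\label{short}
|z^{[T]}(t)|_K\lesssim\ep\qquad\text{for }|t|\leq2L .
\end{equation}

\begin{lemma}\label{lem.boot}
There is $C_1$ such that the following holds for every $C_2$, if $\ep$ is small enough depending on $C_2$. Let
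$T\leq\ep^{-r}+1$. Assume that $z=z^{[T]}$ is global and that, on $\R$,
\begin{equation}\label{boot}
|z|_k\leq C_2\ep,\qquad|z|_{k+1}\leq C_2\ep^{-r},\qquad\mu(T)\leq2\ep^M .
\end{equation}
Then $\mu(T)\leq\ep^M$, and \eqref{concl} holds on $\R$ with $C=C_1$.
\end{lemma}

\begin{proof}
In this proof the implicit constants may depend on $C_2$. By \eqref{boot} and Lemma \ref{lem.PR}(i),
\[
[y^\perp]_{-1/2}\lesssim\ep^M,\qquad[y^\perp]_k\lesssim\ep,\qquad[y^\perp]_{k+1}\lesssim\ep^{-r}.
\]
The norms $[\,\cdot\,]_s$ are log-convex in $s$. We have $(k-s_0)/(k+\frac12)\geq\frac34$ and $M/(2k+3)=r+2$. Therefore
\begin{equation}\label{interp}
[y^\perp]_{s_0}\lesssim\ep^{3M/4},\qquad[y^\perp]_{k+1/2}\lesssim\ep^2 .
\end{equation}

\emph{High modes.} Write $z=\phi_0z+(1-\phi_0)z$, where $\phi_0$ is \eqref{phiT} with $T=0$. By \eqref{short},
$[P(\phi_0z)]_K\lesssim\ep$. So the first term contributes $O(N^{-K})=O(\ep^{2M})$ to $\|y^\perp(0)\|_{-1/2}$. The second
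term vanishes for $|t|\leq L$, so it also contributes $O(\ep^{2M})$, by the decay of $\chi$ and \eqref{eta}. Now
\eqref{inv} with $\Pi=\Pi^\perp$ gives
\[
\mu_\Pi^2\lesssim\ep^{4M}+\kappa\ep\mu_\Pi^2+\ep^{3M/2-r}\mu_\Pi .
\]
Hence $\mu(T)\lesssim\ep^{3M/2-r}$, and so $\mu(T)\leq\ep^M$.

\emph{Low modes.} Let $\Pi$ be the projector on a union of low clusters. Then $\mu_\Pi\lesssim\ep$, and by \eqref{interp}
the right hand side of \eqref{inv} is $O(\kappa\ep^3)$. Since $\|z-y\|_\infty\lesssim\kappa\ep^2$, the same bound holds with
$z$ in place of $y$. For fixed $t$, we apply it to the union of the low clusters whose superaction has increased, and then to
the union of the other low clusters. We get
\begin{equation}\label{low}
\sum_{\alpha\ {\rm low}}|I_\alpha(z(t))-I_\alpha(z(0))|\lesssim\kappa\ep^3 .
\end{equation}
The high superactions add up to $\|\Pi^\perp z\|_{-1/2}^2\lesssim\kappa^2\ep^4$. This proves the second bound in
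\eqref{concl}.

\emph{The norm of order $k$.} From \eqref{low} and (NR.1),
\[
\|\Pi^\leq z(t)\|_k^2\leq c_0^{2k+1}\|\Pi^\leq z(0)\|_k^2+O(N^{2k+1}\kappa\ep^3).
\]
The relations $z_{j+1}=\cA(z_j+g_j)$ give $\Pi^\leq z_k=\cA^k\Pi^\leq z+O(N^k\ep^2)$. For the high modes we write
$\Pi^\perp z_k=\pa_t^ky^\perp+\Pi^\perp Rg_k$. The first term is $O(\ep^2)$ by \eqref{interp}. We have
$\|g_k\|_\infty\lesssim\ep^2$ and $\|\dot g_k\|_\infty\lesssim\ep^{-r}$, so the second term is $O(\kappa\ep^2)$ by Lemma
\ref{lem.PR}(iii). Altogether, by \eqref{eta},
\[
\|z_k(t)\|\leq c_0^{k+1/2}\|z_k(0)\|+O(\ep^{11/8}).
\]
Proposition \ref{local}(i) then gives $|z(t)|_k\leq C_1\ep$, with $C_1$ independent of $C_2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{alternative}}]
Call $T$ \emph{good} if $z^{[T]}$ is global and satisfies the conclusions of Lemma \ref{lem.boot}. For $|t|\geq T+2L$ the
equation is linear and the norms $\|z_j(t)\|$ are constant. So \eqref{short} gives $|z^{[0]}|_K\lesssim\ep$ on $\R$, and hence
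$\mu(0)\lesssim N^{-K}\leq\ep^{2M}$. By Lemma \ref{lem.boot}, $T=0$ is good.

Let $T\leq\ep^{-r}$ be good, and assume that the solution $z$ of \eqref{eq} satisfies $|z(t)|_{k+1}\leq\ep^{-r}$ for
$|t|\leq T$. Let $T'\in[T,T+1]$. Then $z^{[T']}=z$ on $[-T,T]$, and the nonlinearity acts only for a further time $2L+1$ on each
side. We use \eqref{gronwall} at the orders $k$ and $k+1$. It shows that $z^{[T']}$ is global and satisfies the first two bounds
in \eqref{boot}, with $C_2$ depending only on $C_1$.

By Remark \ref{rem.cont}, $z^{[T']}$ depends continuously on $T'$ in the norm $\|\cdot\|_\infty$. So $\mu(T')$ is continuous. By
Lemma \ref{lem.boot} it takes no value in $(\ep^M,2\ep^M]$. Hence it stays below $\ep^M$, and every $T'\in[T,T+1]$ is good.

We iterate this step from $T=0$. We stop at the first integer $T$ such that $T\geq\ep^{-r}$ or
$\sup_{|t|\leq T}|z|_{k+1}>\ep^{-r}$, and we take $T_*:=\min\{T,\ep^{-r}\}$.
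\end{proof}

It remains to exclude the second case of the alternative.

\begin{lemma}\label{lem.poly}
Assume Hypotheses \ref{hyp.g} and \ref{hyp.iso}. Let $z$ be a solution of \eqref{eq} of order $k+1$ such that
$\varrho(t):=|z(t)|_k$ is sufficiently small. Then
\[
|z(t)|_{k+1}^\beta\lesssim|z(0)|_{k+1}^\beta+\Big|\int_0^t\varrho^{1+\beta}dt'\Big| .
\]
\end{lemma}

\begin{proof}
Put $W:=z_{k+1}$. By Proposition \ref{local}(i), $\|SW\|\simeq\varrho\lesssim\|W\|\simeq|z|_{k+1}$. We treat as a remainder any
quantity that is $O({\sf r})$, where ${\sf r}:=\varrho^{1+\beta}\|W\|^{2-\beta}$. Note that $\varrho^2\|W\|\lesssim{\sf r}$.

We write $B$ for $B(z(t))$, and similarly for $\ell$, $U$ and $D$. The function $W$ solves $S\dot W=(1+B)W+f$, where
$f:=g_{k+1}-BW$ depends only on $z_0,\dots,z_k$. The only term of $f$ containing $z_k$ is $(k+1)\dot Bz_k$. So
\[
\|f\|\lesssim\varrho^2,\qquad\dot f=(k+1)\dot BW+O(\varrho^2).
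\]
By Lemma \ref{lem.lin}, the energy $\cE:=\la(1+B)W,W\ra+2\la f,W\ra\simeq\|W\|^2$ satisfies
\begin{equation}\label{Edot}
\dot\cE=(2k+3)\la\dot BW,W\ra+O({\sf r}).
\end{equation}

Let $\Gamma:=U^{-1}\dot U$. Then $\|\Gamma\|+\|\dot\Gamma\|\lesssim\varrho$, and $\Gamma^TS+S\Gamma=0$ because $U$ is symplectic.
Differentiating $1+B=\ell U^TU+D$, we get
\[
\la\dot BW,W\ra=\frac{\dot\ell}{\ell}\la(1+B-D)W,W\ra+2\la(1+B-D)W,\Gamma W\ra+\la\dot DW,W\ra .
\]
By \eqref{lower} and $D(0)=0$, the quantities $\la\dot DW,W\ra$ and $\la DW,W\ra$ are $O({\sf r})$. We have
$\|S\Gamma W\|=\|\Gamma^TSW\|\lesssim\varrho\|SW\|$. So, by polarization with the vectors $W\pm\Gamma W/\varrho$, the quantity
$\la DW,\Gamma W\ra$ is $O({\sf r})$ too. Using the equation for $W$, we obtain
\[
\la\dot BW,W\ra=\frac{\dot\ell}{\ell}\cE+2\la S\dot W,\Gamma W\ra+O({\sf r}).
\]
The bilinear form $\la Sw,\Gamma w'\ra$ is symmetric, $W$ is continuous and $SW$ is $C^1$. Hence
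\[
\frac d{dt}\la SW,\Gamma W\ra=2\la S\dot W,\Gamma W\ra+\la SW,\dot\Gamma W\ra .
\]
Both $\la SW,\Gamma W\ra$ and $\la SW,\dot\Gamma W\ra$ are $O(\varrho^2\|W\|)$. Inserting these relations in \eqref{Edot}, we find that
\[
\cF:=\ell^{-(2k+3)}\big(\cE-(2k+3)\la SW,\Gamma W\ra\big)
\]
satisfies $\cF\simeq\|W\|^2$ and $|\dot\cF|\lesssim{\sf r}\lesssim\varrho^{1+\beta}\cF^{1-\beta/2}$. The thesis follows by integration.
\end{proof}

\begin{proof}[{\bf Conclusion of the proof of Theorem \ref{main}}]
We apply Theorem \ref{alternative} with an integer $r'>r/\beta$ in place of $r$. Suppose that $T_*<\ep^{-r}$. Then
$\sup_{|t|\leq T_*}|z|_{k+1}>\ep^{-r'}$. But $|z|_k\lesssim\ep$ on this interval, so Lemma \ref{lem.poly} gives
\[
|z(t)|_{k+1}\lesssim\ep(1+\ep^{1-r})^{1/\beta}\lesssim\ep^{1-r'} .
\]
This is a contradiction for small $\ep$. Hence $T_*\geq\ep^{-r}$.
\end{proof}

\section{Applications}\label{appli}

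Let $\cM$ be a smooth compact Riemannian manifold of dimension $d\geq1$, with smooth, possibly empty, boundary. Let $\Delta$ be the
Laplacian with Dirichlet or Neumann conditions. The eigenvalues $\lambda_j\geq0$ of $-\Delta$ satisfy $1+\lambda_j\simeq j^{2/d}$. We
denote by $H^1_\Delta$ the form domain of $\Delta$, and we put $H^i_\Delta:=H^i\cap D(\Delta)$ for $i\geq2$. Maps into a target manifold
are written in a chart centered at the equilibrium.

\begin{definition}\label{def.age}
An equation has the \emph{almost global existence property} if, for all integers $r\geq1$ and $s_1>d/2+2$, there exist $s$, $K$, $\ep_0$
and $C$ such that the following holds. Assume that the Cauchy data have norm at most $\ep<\ep_0$ in $H^s$. Assume also that the time
derivatives at $t=0$ of orders $0,\dots,K+1$, computed from the equation, satisfy the boundary condition. Then there is a unique solution
$u\in C^2([-\ep^{-r},\ep^{-r}];H^{s_1}_\Delta)$, and
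\[
\|u(t)\|_{H^{s_1}}+\|\pa_tu(t)\|_{H^{s_1}}\leq C\ep\qquad\text{for }|t|\leq\ep^{-r}.
\]
\end{definition}

The compatibility conditions are void if $\cM$ is closed, and they hold for data vanishing near the boundary. In each example we take
$\nu=s_1-1$. If $s$ is large compared with $K$, Moser's product estimates show that the time derivatives at $t=0$ form a compatible jet of
size $O(\ep)$ in $\bX_K$. So the property follows from Theorem \ref{main}, used with $r+1$, as soon as its hypotheses are verified. The next
two lemmas do most of this work.

\begin{lemma}\label{lem.nr}
Let ${\sf w}(\lambda)=1$, or ${\sf w}(\lambda)=\sqrt{\lambda+m_0}$ with $m_0>0$. For almost every $m>0$, the frequencies
${\sf w}(\lambda_j)\sqrt{\lambda_j+m}$ satisfy Hypothesis \ref{hyp.nr}.
\end{lemma}

\begin{proof}
We put $\lambda_j$ and $\lambda_{j+1}$ in the same cluster when $\lambda_{j+1}-\lambda_j<(1+\lambda_j)^{-d}$. Since
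$\sum_j(1+\lambda_j)^{-d}<\infty$, the clusters have bounded diameter. This gives (NR.1).

Fix $n$ and a compact interval $I\subset(0,\infty)$. Below $N$ is a large integer, and $C$ depends only on $n$, $I$, ${\sf w}$ and $\cM$. Take
eigenvalues $\lambda_{j_1},\dots,\lambda_{j_n}\leq N$ and signs $\sigma_i$ whose sum over some cluster $\Omega$ is not zero. Put
${\sf w}_i:={\sf w}(\lambda_{j_i})$, $x_i:=(\lambda_{j_i}+m)^{-1}$ and
\[
f(m):=\sum_i\sigma_i{\sf w}_i\sqrt{\lambda_{j_i}+m}.
\]
Then $f^{(q)}(m)=c_q\sum_i\sigma_i{\sf w}_ix_i^{q-1/2}$, with $c_q\neq0$.

Fix $m\in I$. The $\lambda_{j_i}$ in $\Omega$ are at distance at least $(1+N)^{-d}$ from the others. So there is a function on
$[(N+m)^{-1},m^{-1}]$, with $C^n$ norm at most $N^C$, that equals $x_i^{1/2}/{\sf w}_i$ at $x_i$ if $\lambda_{j_i}\in\Omega$, and vanishes at the
other $x_i$. Let $\sum_{q<n}\kappa_qx^q$ be its interpolation polynomial at the distinct points $x_i$. By Newton's formula with divided differences,
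$|\kappa_q|\leq N^C$. Therefore
\[
1\leq\Big|\sum_{i:\,\lambda_{j_i}\in\Omega}\sigma_i\Big|=\Big|\sum_{q<n}\frac{\kappa_q}{c_q}f^{(q)}(m)\Big|
\leq N^C\max_{q<n}|f^{(q)}(m)| .
\]
We also have $\|f\|_{C^n(I)}\leq N^C$. So $I$ splits into $N^C$ intervals, on each of which one derivative $f^{(q)}$, $q<n$, has modulus at least
$N^{-C}$. Recall that, if $|f^{(q)}|\geq A$ on an interval and $q\geq1$, then the set $\{|f|\leq\rho\}$ in it has measure $O((\rho/A)^{1/q})$. Hence,
for large $\tau$, the set $\{m\in I:|f(m)|<N^{-\tau}\}$ has measure at most $N^{C-\tau/n}$.

There are at most $N^C$ functions $f$. For large $\tau$, the Borel--Cantelli lemma shows that almost every $m\in I$ satisfies $|f(m)|\geq N^{-\tau}$ for
all large $N$ and all $f$. Eigenvalues are bounded by a power of the frequencies, so this gives (NR.2).
\end{proof}

For $u:\cM\to\R^n$ consider
\begin{equation}\label{G0}
G_0(u):=\int_\cM\Big(\tfrac12\big(h(u)-1\big)\nabla u:\nabla u+b(x,u):\nabla u+F(x,u)\Big)dx ,
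\end{equation}
where the colon denotes contraction over all indices. The matrix $h$ is symmetric, with $h(0)=1$. The coefficient $b$ is an $n$-tuple of vector fields, which
in the Neumann case are tangent to the boundary. All the coefficients are smooth, and $b=O(|u|^2)$, $F=O(|u|^3)$. Let $A$ be $-\Delta$ plus a constant positive
diagonal matrix. We endow $H^1_\Delta$ with the norm $\|w\|_A^2:=\la Aw,w\ra_{L^2}$.

\begin{lemma}\label{lem.var}
On a small ball of $H_\Delta^{\nu+1}$, the gradient $A^{-1}dG_0$ is regular, and its differential is regular with values in $\cL(H^{i+1}_\Delta)$ for
$0\leq i\leq\nu$. Moreover the quadratic form
\begin{equation}\label{form}
\|w\|_A^2+d^2G_0(u)(w,w)-\|h(u)^{1/2}w\|_A^2
\end{equation}
has a derivative in $u$ of norm $O(\|w\|_{L^2}\|w\|_{H^1})$.
\end{lemma}

\begin{proof}
We have $d^2G_0(u)(w,w')=\int({\sf P}:\nabla w'+{\sf Q}\cdot w')$, where
\[
{\sf P}=(h(u)-1)\nabla w+(dh(u)w)\nabla u+d_ub(x,u)w .
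\]
The term ${\sf Q}$ is also linear in $(w,\nabla w)$, with coefficients that are smooth functions of $(x,u,\nabla u)$. Since $\nu>d/2+1$, multiplication by elements of
$H^\nu$ is bounded on $H^i$ for $0\leq i\leq\nu$. So ${\sf P},{\sf Q}\in H^i$ when $w\in H^{i+1}$, and they depend regularly on $u$. This settles the case $i=0$.

For $i\geq1$ we integrate by parts. There is no boundary term: in the Dirichlet case $w'$ vanishes on the boundary, and in the Neumann case the normal component of ${\sf P}$
does. The differential is thus $A^{-1}({\sf Q}-{\rm div}\,{\sf P})$, which lies in $H^{i+1}_\Delta$ by elliptic regularity. The claim on the gradient follows by integration
from $u=0$.

In \eqref{form} the terms $\int h(u)\nabla w:\nabla w$ cancel. Each of the remaining terms has at most one derivative on $w$. Its coefficient depends regularly on $u$, with values
in $L^\infty$.
\end{proof}

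\subsection{Schr\"odinger maps and the Landau--Lifshitz equation}\label{sec.SM}

Let $u=(u',u'')$ take values in $\R^n\times\R^n$, and put $J(u',u''):=(-u'',u')$. With $G_0$ as in \eqref{G0}, consider
\begin{equation}\label{SM}
J\pa_tu=Au+\nabla_{L^2}G_0(u),\qquad A:={\rm diag}(-\Delta+m_0,-\Delta+m).
\end{equation}
The Schr\"odinger map equation into a K\"ahler manifold has this form in Darboux coordinates, when one adds a potential with quadratic part
$\frac12(m_0|u'|^2+m|u''|^2)$. In that case $h$ is the metric of the target, and it is a symplectic matrix: $hJh=J$. For $n=1$ this means $\det h=1$.

\begin{theorem}\label{thm.SM}
For every $m_0>0$ there is a set of zero measure such that, for $m>0$ outside it, the following holds. Equation \eqref{SM} has the almost global existence property for all $b$, $F$
and all $h$ such that $hJh=J$. In particular this is true for the Landau--Lifshitz equation \eqref{LL} near ${\bf e}_3$.
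\end{theorem}

\begin{proof}
Take $E=H^1_\Delta$ with the norm $\|\cdot\|_A$, and put
\[
X_i=H^{i+1}_\Delta\ \ (i\leq\nu),\qquad S=A^{-1}J,\qquad g=A^{-1}dG_0 .
\]
Then $\la Sw,w'\ra=\int Jw\cdot w'$, and \eqref{elliptic} holds. The frequencies are $\sqrt{(\lambda_j+m_0)(\lambda_j+m)}$. Hence $E^{1/2}=X_1$ and $E^{-1/2}=L^2$, with equivalent norms.
Hypotheses \ref{hyp.g} and \ref{hyp.nr} follow from Lemmas \ref{lem.var} and \ref{lem.nr}.

Let $\ell=1$ and $U(u)w:=h(u)^{1/2}w$. The square root of a positive symmetric symplectic matrix is symplectic, so $U^TSU=S$. The quadratic form of $D$ is \eqref{form}. Since
$\|w\|_{L^2}\lesssim\|w\|^{1/2}\|Sw\|^{1/2}$, Hypothesis \ref{hyp.iso} holds with $\beta=\frac12$.

Equation \eqref{LL} is the Hamiltonian system of $\frac12\int(|\nabla{\bf n}|^2+m_0n_1^2+mn_2^2)$ with respect to the area form of $\mathbb S^2$. The chart
$u=\sqrt{2/(1+n_3)}\,(n_1,n_2)$ preserves the area. In this chart the round metric has $h(0)=1$ and $\det h=1$, and $(n_1,n_2)=u+O(|u|^3)$. So \eqref{LL} takes the form \eqref{SM}.
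\end{proof}

\begin{remark}
The condition $hJh=J$ was used only for Hypothesis \ref{hyp.iso}. Theorem \ref{alternative} therefore applies to the quasilinear Schr\"odinger equation \eqref{SM} with an arbitrary $h$.
\end{remark}

\subsection{Derivative Schr\"odinger equations with spectral multipliers}

Let $\cM$ be closed, and let $(e_j)$ be a real orthonormal basis of eigenfunctions of $\Delta$. Fix $n_0\geq0$ and define $Ve_j:=v_je_j$, where the $v_j$ are independent and uniformly
distributed in $[0,(1+\lambda_j)^{-n_0}]$. This is the analogue of the convolution potentials of \cite{BFM}. We identify $\R^2$ with $\mathbb C$ and consider
\begin{equation}\label{DNLS}
\im\pa_t\psi=-\Delta\psi+V\psi+\nabla_{L^2}G_0(\psi),\qquad\det h=1 .
\end{equation}
An example with $h=1$ is the nonlinearity $f(|\psi|^2)\psi+\im|\psi|^2\,{\sf b}\cdot\nabla\psi$, where $f$ is real with $f(0)=0$ and ${\sf b}$ is a divergence free vector field.

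\begin{theorem}
For almost every $V$, all the equations \eqref{DNLS} have the almost global existence property.
\end{theorem}

\begin{proof}
The operator $V$ is bounded on every $H^s$. So Lemma \ref{lem.var} and the proof of Theorem \ref{thm.SM} apply with $A=-\Delta+V$, and only Hypothesis \ref{hyp.nr} has to be checked.
Almost surely the frequencies $\omega_j=\lambda_j+v_j$ are positive and distinct, and we let each of them be a cluster. Consider a nonzero integer vector $(k_j)$, with $\sum|k_j|\leq p$,
supported where $\lambda_j\leq N$. Conditioning on all the $v_j$ but one, we see that $|\sum k_j\omega_j|<N^{-\tau}$ has probability at most $2N^{-\tau}(1+N)^{n_0}$. There are $O(N^{pd/2})$
such vectors, so the Borel--Cantelli lemma gives (NR.2).
\end{proof}

\subsection{Wave maps with a potential}\label{sec.WM}

Let $(\mathcal Y,h)$ be a Riemannian manifold and let $\mathcal W\in C^\infty(\mathcal Y)$. Assume that $\mathcal W$ has a critical point at which its Hessian equals $mh$. Near this point we
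consider
\begin{equation}\label{WM}
\nabla_t\pa_tu-{\rm tr}\,\nabla du+{\rm grad}\,\mathcal W(u)=0,\qquad u(t):\cM\to\mathcal Y .
\end{equation}
The basic example is the massive sigma model, where $\mathcal Y=\mathbb S^n$ and $\mathcal W=m(1-u_{n+1})$.

\begin{theorem}\label{thm.WM}
There is a set of zero measure, depending only on $\cM$ and on the boundary condition, such that for $m>0$ outside it all the equations \eqref{WM} have the almost global existence property.
\end{theorem}

\begin{proof}
Choose a chart with $h(0)=1$, and put $v:=h(u)\pa_tu$ and $A:=-\Delta+m$. Take $E=H^1_\Delta\times L^2$, with $\|(u,v)\|^2=\|u\|_A^2+\|v\|_{L^2}^2$, and
\[
X_i=H_\Delta^{i+1}\times(H^i\cap H^1_\Delta)\ \ (1\leq i\leq\nu),\qquad S(u,v)=(-A^{-1}v,u).
\]
Then \eqref{elliptic} holds, and the frequencies are $\sqrt{\lambda_j+m}$, so Lemma \ref{lem.nr} applies. Equation \eqref{WM} is \eqref{eq} with
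\[
G(u,v)=G_0(u)+\frac12\int_\cM\big(h(u)^{-1}-1\big)v\cdot v\,dx ,
\]
where $b=0$ and $F=\mathcal W-\mathcal W(0)-\frac m2|u|^2$. The second term of $G$ contributes to $g$ the pair
\[
\Big(\tfrac12A^{-1}\big[\pa_u(h^{-1})v\cdot v\big],\ (h^{-1}-1)v\Big).
\]
By the product estimates and Lemma \ref{lem.var}, $B$ is regular with values in each $\cL(X_i)$. Since $X_1=E^1$, interpolation gives the same for $\cL(E^{1/2})$. So Hypothesis \ref{hyp.g} holds.

Let $\ell=1$ and $U(u,v)(w,w'):=(h(u)^{1/2}w,\,h(u)^{-1/2}w')$. This operator preserves the symplectic form $\int(w_1\cdot w_2'-w_1'\cdot w_2)$. In the quadratic form of $D$ the terms
$\int h^{-1}w'\cdot w'$ cancel. What is left is \eqref{form}, plus terms with bounded coefficients that contain an undifferentiated factor $w$. Since $\|w\|_{L^2}\leq\|S(w,w')\|$, Hypothesis
\ref{hyp.iso} holds with $\beta=1$.
\end{proof}

\subsection{The Kirchhoff equation}

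In the last example the speed of propagation depends on the solution. Consider
\begin{equation}\label{Kir}
\pa_t^2u-\Big(1+\int_\cM|\nabla u|^2dx\Big)\Delta u+mu+\pa_uF(x,u)=0,
\end{equation}
with $F$ smooth and $F=O(|u|^3)$.

\begin{theorem}
For $m$ as in Theorem \ref{thm.WM}, equation \eqref{Kir} has the almost global existence property for every $F$.
\end{theorem}

\begin{proof}
We use the spaces of Section \ref{sec.WM}, with $v=\pa_tu$ and $G=\frac14\|\nabla u\|_{L^2}^4+\int F$. The first term of $G$ contributes $(\|\nabla u\|_{L^2}^2(1-mA^{-1})u,0)$ to $g$. Together with Lemma
\ref{lem.var}, this gives Hypothesis \ref{hyp.g}. Put
\[
\ell:=(1+\|\nabla u\|_{L^2}^2)^{1/2},\qquad U(w,w'):=(\ell^{1/2}w,\ell^{-1/2}w').
\]
Then $U$ is symplectic, and the quadratic form of $D$ is
\[
m(1-\ell^2)\|w\|_{L^2}^2+2\Big(\int w\,\Delta u\Big)^2+\int\pa_u^2F(x,u)\,w^2 .
\]
Its derivative in $u$ is $O(\|w\|_{L^2}^2)$, so Hypothesis \ref{hyp.iso} holds with $\beta=1$.
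\end{proof}

\appendix

\section{The Cauchy problem}\label{app}

We start with the standard energy identity for the linear equation.

\begin{lemma}\label{lem.lin}
Let $\sB(t)$ be a $C^1$ family of symmetric operators on $E$, with $\|\sB\|\leq\frac12$, and let $f$ be locally Lipschitz with values in $E$. Let $w\in L^\infty_{\rm loc}(E)$ solve
$S\dot w=(1+\sB)w+f$ on an open interval. Then $w$ is continuous, and
\begin{equation}\label{energy}
\frac d{dt}\big(\la(1+\sB)w,w\ra+2\la f,w\ra\big)=\la\dot\sB w,w\ra+2\la\dot f,w\ra .
\end{equation}
\end{lemma}

\begin{proof}
If $w$ is $C^1$, then \eqref{energy} follows from $\la S\dot w,\dot w\ra=0$. In general, let $w^n=\varsigma_n*w$ be a mollification in time. It solves the same equation with the source
\[
f^n=\varsigma_n*f+\varsigma_n*(\sB w)-\sB(\varsigma_n*w).
\]
By Friedrichs' commutator lemma, $f^n\to f$ in $W^{1,1}_{\rm loc}(E)$. We apply \eqref{energy} and Gronwall's lemma to $w^n-w^{n'}$, starting from a Lebesgue point of $w$. This shows that $w^n$ converges locally
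uniformly, and \eqref{energy} passes to the limit.
\end{proof}

\begin{remark}\label{rem.cont}
Let $z$ and $z'$ be small solutions in $C^1(X)$ of \eqref{eqphi}, with cutoffs $\phi$ and $\phi'$ and the same datum. Their difference solves the equation of Lemma \ref{lem.lin}, with
\[
\sB=\phi\int_0^1B\big(z'+\theta(z-z')\big)d\theta,\qquad f=(\phi-\phi')g(z').
\]
By Gronwall's lemma, on bounded intervals $\|z-z'\|$ is at most a constant times $\|\phi-\phi'\|_{C^1}$. This gives uniqueness. Where both cutoffs vanish, $\|z-z'\|$ is constant. So we also get the continuity of
$T\mapsto z^{[T]}$ in the norm $\|\cdot\|_\infty$.
\end{remark}

\begin{proof}[{\bf Proof of Proposition \ref{local}}]
(i) Given $Y\in E$, consider the system in $\bX_K$
\begin{equation}\label{chart}
z_j-Sz_{j+1}+g_j=0\quad(0\leq j<K),\qquad z_K+g_K=Y .
\end{equation}
By \eqref{elliptic}, its linear part is a triangular isomorphism of $\bX_K$. So for small $Y$ it has a unique small solution $\bz=\Psi(t,Y)$. The map $\Psi$ is regular, $\Psi(t,0)=0$, and
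$|\bz|_K\simeq\|Y\|\simeq\|z_K\|$. In particular the small compatible data are parametrized by a ball of $E$.

Now let $Y=SW$ with $W\in E$, and put $z_{K+1}:=W$. For $1\leq j\leq K+1$ write $g_j=\sB z_j+f_j$, where $\sB:=\phi B(z_0)$. The term $f_j$ involves only $z_0,\dots,z_{j-1}$. So it is a regular function of $(t,\bz)$
with values in $X_{K+1-j}$, and it vanishes to second order at $\bz=0$. The operator $1+\sB$ is invertible on every $X_i$, and
\begin{equation}\label{gain}
z_j=(1+\sB)^{-1}(Sz_{j+1}-f_j),\qquad1\leq j\leq K .
\end{equation}
By downward induction, $z_j\in X_{K+1-j}$ and $|(\bz,W)|_{K+1}\lesssim\|W\|+|\bz|_K\lesssim\|W\|$. This proves (i).

(ii) We solve the closed equation for the top derivative,
\begin{equation}\label{top}
S\dot W=(1+\sB)W+f_{K+1}(t,\bz),\qquad\bz=\Psi(t,SW).
\end{equation}
We choose $\rho_K$ so small that $SW(t_0)$ lies well inside the domain of $\Psi$. Consider the Galerkin approximations $W^n$, obtained by projecting the right hand side of \eqref{top} and the datum on the frequencies
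$\omega\leq n$. They satisfy $\|S\dot W^n\|\lesssim\|W^n\|$, and hence $|\dot\bz^n|_K\lesssim\|W^n\|$. The identity \eqref{energy} holds for them, and the energy in it is equivalent to $\|W^n\|^2$. Its derivative is
therefore $O(\|W^n\|^3)$.

So the $W^n$ are defined and bounded on an interval around $t_0$ whose length depends only on an upper bound for $\|W(t_0)\|$. Since $S$ is compact, a subsequence satisfies $SW^n\to SW$ uniformly, and
$W^n(t)\rightharpoonup W(t)$ for every $t$. Then $\bz^n\to\bz$ uniformly in $\bX_K$. The limit solves \eqref{top}, and $SW$ is Lipschitz. Hence $\bz$ is the integral of its derivative, which exists almost everywhere in
$\bX_K$.

We check that $\dot z_j=z_{j+1}$. Put $d_j:=\dot z_j-z_{j+1}$ for $0\leq j\leq K$; by (i), $(d_j)\in\bX_K$. We differentiate \eqref{chart} in time, and we use \eqref{top} and the identity
$g_{j+1}=\pa_tg_j+\sum_i\pa_{z_i}g_j\,z_{i+1}$. We get
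\[
d_j-Sd_{j+1}+\sum_i\pa_{z_i}g_j\,d_i=0\quad(j<K),\qquad d_K+\sum_i\pa_{z_i}g_K\,d_i=0 .
\]
This is the linearization of \eqref{chart} with zero right hand side, so all the $d_j$ vanish. Thus $z_0$ solves \eqref{eqphi}. Lemma \ref{lem.lin} shows that $W$ is continuous, and by \eqref{gain} the solution is of
order $K+1$.

Since $\dot z_j=z_{j+1}$, we have $\|\dot\sB\|\lesssim|z|_K$ and $\|\dot f_{K+1}\|\lesssim|z|_K\|W\|$. So \eqref{energy} gives \eqref{gronwall}, and this bound allows us to continue the solution as long as
$|z|_K<\rho_K$. Uniqueness is contained in Remark \ref{rem.cont}.
\end{proof}

\end{document}
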